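\documentclass[a4paper,11pt]{article}

\usepackage{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\title{Every flow-admissible signed graph\\ has a nowhere-zero 8-flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every signed graph with a nowhere-zero integer flow has a
nowhere-zero $8$-flow. Bouchet conjectured in 1983 that a $6$-flow always
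exists. The best previous general bound was $11$, and $8$ was known for
$3$-edge-connected signed graphs. We construct a $\Z_6$-flow around an extremal
family of disjoint circuits that cross the $2$-edge-cuts, and lift it to the
integers with Tutte's factor theorem.
\end{abstract}

\section{Introduction}\label{sec:intro}

The study of circuits and matchings in cubic graphs is closely tied to
nowhere-zero flows. The $3$-Decomposition Conjecture, recently proved by
Ma~\cite{Ma}, was itself posed in a thesis on that subject~\cite{HO}. This
paper concerns one of the main open flow problems, the one for signed graphs.

In a \emph{signed graph} every edge is positive or negative. A positive edge is
directed from one end to the other, while a negative edge is directed towards
both ends or away from both. A \emph{nowhere-zero $k$-flow} assigns values in
$\{\pm1,\dots,\pm(k-1)\}$ to the edges so that inflow equals outflow at every
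vertex. A signed graph is \emph{flow-admissible} if it has such a flow for
some~$k$. When all edges are positive, Jaeger~\cite{Jaeger} proved that one can
take $k=8$, and Seymour~\cite{Seymour} that one can take $k=6$. Bouchet, who
came to signed flows through duality on non-orientable surfaces, proposed that
signs do not change this bound.

\begin{conjecture}[Bouchet~\cite{Bouchet}]\label{conj:bouchet}
  Every flow-admissible signed graph has a nowhere-zero $6$-flow.
\end{conjecture}

Bouchet showed that $6$ cannot be lowered, and proved the statement with $216$
in its place. This was reduced to $30$ by Z\'yka~\cite{Zyka}, to $12$ by
DeVos~\cite{DeVos}, and to $11$ by DeVos, Li, Lu, Luo, Zhang, and
Zhang~\cite{DLLLZZ}.

Better bounds are known under extra hypotheses. Raspaud and Zhu~\cite{RZ}
obtained $4$ for $4$-edge-connected signed graphs. Luo, M\'a\v{c}ajov\'a,
\v{S}koviera, and Zhang~\cite{LMSZ} obtained $8$ when the underlying graph has a
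nowhere-zero $4$-flow. The two results closest to ours are the bound $8$ of
DeVos, Nurse, and \v{S}\'amal~\cite{DNS} for $3$-edge-connected signed graphs,
and Nurse's proof~\cite{Nurse} of Conjecture~\ref{conj:bouchet} for cyclically
$5$-edge-connected cubic signed graphs.

We do not settle Conjecture~\ref{conj:bouchet}. We prove that Jaeger's bound
holds with no extra hypothesis.

\begin{theorem}\label{thm:main}
  Every flow-admissible signed graph has a nowhere-zero $8$-flow.
\end{theorem}

The obstacle is that cuts of size one and two cannot be reduced away as they
are in ordinary graphs. For example, let a positive and a negative edge in
parallel carry the values $x$ and $y$ in a cubic graph. The two adjacent edges
then carry $\pm(x+y)$ and $\pm(x-y)$. These never have the same absolute value,
so the pair cannot be replaced by a single edge of either sign. A graph may
contain many such constraints, and they may be nested.

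To separate the two kinds of cut we allow \emph{legs}, that is, edges with only
one end. A \emph{piece} is a $2$-edge-connected signed graph, possibly with
legs and possibly with only one vertex, in which every vertex has degree three.
A \emph{side} of a piece is a vertex set that meets no leg and is joined to its
complement by exactly two edges. A side is \emph{unbalanced} if it contains a
circuit with an odd number of negative edges. Theorem~\ref{thm:main} will
follow from the next statement.

\begin{theorem}\label{thm:piece}
  Let $B$ be a flow-admissible piece in which every side is unbalanced. Then
  $B$ has a nowhere-zero $8$-flow whose values on the legs lie in
  $\{\pm2,\pm4\}$. If $B$ has legs, the value on any one of them may be
  prescribed within this set.
\end{theorem}

Taking all edges negative in Theorem~\ref{thm:main} gives a statement about
ordinary graphs. Akbari, Ghareghani, Khosrovshahi, and Mahmoody~\cite{AGKM}
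conjectured it with $5$ in place of $7$.

\begin{corollary}\label{cor:zero-sum}
  If the edges of a graph can be labelled with nonzero integers that sum to zero
  at every vertex, then this can be done with labels of absolute value at
  most~$7$.
\end{corollary}

Like the proof in~\cite{Ma}, our proof combines an extremal family of disjoint
circuits with a matching argument and a count over components, although it uses
no result of that paper. We build a nowhere-zero $\Z_6$-flow and lift it to the
integers. As in Nurse's work~\cite{Nurse}, the lifting is a matching problem.
Once the values $\pm7$ are allowed, its obstructions come from a global parity
condition and from sides whose two cut edges have even values. We therefore
route circuits with odd values through as many sides as possible. On a circuit
through several minimal sides, all but one of those sides can be made to accept
arbitrary lifts on their cut edges, and so can be deleted. Extremality bounds
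the number of harmful sides that remain, and a count modulo six shows that they
are too few to prevent a lift.

Section~\ref{sec:prelim} gives notation and the three external theorems that we
need. Theorem~\ref{thm:piece} is proved in Section~\ref{sec:piece}, and
Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:remarks}
describes what separates the argument from Conjecture~\ref{conj:bouchet}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and may have loops, parallel edges, and legs. Legs count
towards degrees, but are ignored when we speak of connectivity. For a vertex
set $S$, let $\delta(S)$ be the set of edges, including legs, with exactly one
end in $S$. A \emph{circuit} is a connected $2$-regular subgraph without legs.
An \emph{even subgraph} is an edge-disjoint union of circuits. We often use the
fact that a $2$-edge-connected graph with at least two vertices and maximum
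degree at most three has no loop or cut vertex. Any two of its vertices or
edges therefore lie on a common circuit.

A leg has one half-edge and every other edge has two. A half-edge $h$ has an
end $v_h$ and a direction $\tau(h)\in\{\pm1\}$. An edge with two half-edges is
positive if their directions differ, and negative otherwise. For a function $f$
from the edges to an abelian group, put
\[
  \partial f(v)=\sum_{e}\ \sum_{h\in e:\,v_h=v}\tau(h)f(e).
\]
We say that $f$ is \emph{conserved} at $v$ if $\partial f(v)=0$, and is a
\emph{flow} if it is conserved everywhere. For every vertex set $S$,
\begin{equation}\label{eq:sum}
  \sum_{v\in S}\partial f(v)
  =\sum_{e\in\delta(S)}\pm f(e)
   +\sum_{e\text{ negative, inside }S}\pm2f(e).
\end{equation}
\emph{Switching} at a vertex reverses all half-edges at that vertex, and does
not change the set of flows. A graph is \emph{balanced} if each of its circuits
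has an even number of negative edges. Equivalently, its edges other than legs
can all be made positive by switching.

Let $R$ be a single vertex, a path, or a circuit, and suppose that all edges
meeting $R$ but not on $R$ have values in $\Z_3$. Solving the equations along
$R$ one at a time gives the following two facts.
\begin{enumerate}[(R1)]
  \item If $R$ is an unbalanced circuit, its edges can be given values in
    $\Z_3$ so that conservation holds on $V(R)$.
  \item If all edges of $R$ are positive, this is possible if and only if the
    other edges contribute a total of zero to $\sum_{v\in V(R)}\partial f(v)$.
\end{enumerate}

We identify $\Z_6$ with $\Z_2\times\Z_3$. An edge with a value in $\Z_6$ is
\emph{odd} or \emph{even} according to that value. By~\eqref{eq:sum}, a
$\Z_6$-flow has an even number of odd edges in every set $\delta(S)$.

\begin{theorem}[Seymour~\cite{Seymour}]\label{thm:seymour}
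  Every bridgeless graph without legs or negative edges has a nowhere-zero
  $6$-flow.
\end{theorem}

\begin{theorem}[DeVos, Li, Lu, Luo, Zhang, and Zhang~\cite{DLLLZZ}]\label{thm:balanced}
  Every flow-admissible signed graph without legs has a nowhere-zero
  $\Z_6$-flow in which the number of odd negative edges is even.
\end{theorem}

The third tool is the bidirected form of Tutte's factor theorem
\cite{Tutte1952,EJ}; see Schrijver~\cite[Chapter~36]{Schrijver}. In that
setting a leg is an edge whose second end carries no constraint. For
$\alpha\colon V(G)\to\{0,\pm1\}$, write
\[
  A=\{v:\alpha(v)\ne0\},\qquad c_e=\sum_{h\in e}\tau(h)\alpha(v_h).
\]
Then $\sum_v\alpha(v)\partial f(v)=\sum_e c_ef(e)$ for every $f$.

\begin{theorem}[Tutte; Edmonds and Johnson]\label{thm:factor}
  Let $G$ be a signed graph, let $l_e<u_e$ be integers for each edge $e$, and
  let $b\colon V(G)\to\Z$. Given $\alpha\colon V(G)\to\{0,\pm1\}$, put
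  $y^\alpha(e)=u_e$ if $c_e\ge0$ and $y^\alpha(e)=l_e$ otherwise. Let
  $o(\alpha)$ count the components $K$ of $G-A$ that meet no leg of $G$ and for
  which $b(K)+y^\alpha(\delta(K))$ is odd. There is an integer function $y$ with
  $l_e\le y(e)\le u_e$ and $\partial y=b$ if and only if, for every $\alpha$,
  \begin{equation}\label{eq:factor}
    o(\alpha)\le\sum_e c_ey^\alpha(e)-\sum_v\alpha(v)b(v).
  \end{equation}
\end{theorem}

\section{Proof of Theorem~\ref{thm:piece}}\label{sec:piece}

The first three subsections provide the lifting criterion, the structure of
minimal sides, and the family of circuits. They are combined in
Section~\ref{sec:complete}.

\subsection{Preliminary lemmas}

Let $\varphi$ be a nowhere-zero $\Z_6$-flow of a signed graph $G$. Suppose that
some legs $e$ are \emph{fixed}, meaning that they are given integers
$a_e\equiv\varphi(e)\pmod 6$ with $\abs{a_e}\le7$. The other legs are
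\emph{free}. A \emph{lift} of $\varphi$ is an integer flow
$f\equiv\varphi\pmod6$ with $\abs f\le7$ that equals $a_e$ on each fixed leg.
Every lift is a nowhere-zero $8$-flow.

Given $\alpha$, define the \emph{weight} of an edge by
\[
  w(e)=
  \begin{cases}
    c_ea_e&\text{if $e$ is fixed},\\
    \max\{c_ex: x\equiv\varphi(e)\ (\mathrm{mod}\ 6),\ \abs x\le7\}
      &\text{otherwise}.
  \end{cases}
\]
Up to sign, the set of possible $x$ is $\{-5,1,7\}$, $\{-4,2\}$, or $\{-3,3\}$.
So an edge that is not fixed has nonnegative weight, and if it also lies in
$\delta(A)$, then
\begin{equation}\label{eq:weights}
  w(e)\ge2,\qquad\text{and}\qquad w(e)\ge3\ \text{ if $e$ is odd}.
\end{equation}
Call a component of $G-A$ \emph{open} if it meets a free leg, and \emph{closed}
otherwise. Let $q$ be the number of closed components.

\begin{lemma}\label{lem:barrier}
  Suppose that $\varphi$ has no lift.
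  \begin{enumerate}[(a)]
    \item Some $\alpha$ satisfies $w(E(G))\le6q-6$.
    \item Let $z\equiv\varphi\pmod6$ be an integer function equal to $a_e$ on
      the fixed legs. If there is no free leg and $12$ divides
      $\sum_v\partial z(v)$, then some $\alpha$ satisfies $w(E(G))\le6q-12$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Take an integer function $z\equiv\varphi\pmod6$ equal to $a_e$ on the fixed
  legs, and put $b=-\partial z/6$. The lifts are the functions $z+6y$, where $y$
  is integral, vanishes on the fixed legs, and satisfies $\partial y=b$ and
  $\abs{z+6y}\le7$. The last condition confines $y(e)$ to an interval containing
  at least two integers. Apply Theorem~\ref{thm:factor} after deleting the fixed
  legs. The right-hand side of~\eqref{eq:factor} is the integer $w(E(G))/6$.
  Hence some $\alpha$ has $w(E(G))/6<o(\alpha)\le q$, which proves~(a).

  In~(b) no legs remain, so $c_e$ is odd exactly when $e\in\delta(A)$. Modulo
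  two, the right-hand side of~\eqref{eq:factor} is
  $y^\alpha(\delta(A))+b(A)$, and the left-hand side is
  $y^\alpha(\delta(A))+b(V(G)\setminus A)$. These agree because $b(V(G))$ is
  even. Thus $w(E(G))/6\le o(\alpha)-2$.
\end{proof}

Part~(b) is enough for pieces with few sides.

\begin{lemma}\label{lem:few}
  Let $B$ be a piece with at most $s$ pairwise disjoint sides, and let $\varphi$
  be a nowhere-zero $\Z_6$-flow of $B$. Suppose that all legs are fixed, that
  \[
    2s+\sum_{e\text{ a leg}}\max\{\abs{a_e},2\}<12,
  \]
  and that one of the following holds.
  \begin{enumerate}[(i)]
    \item There are no legs, and the number of odd negative edges is even.
    \item Exactly one leg $e$ has $a_e\not\equiv0\pmod3$.
  \end{enumerate}
  Then $B$ has a nowhere-zero $8$-flow with value $a_e$ on each leg $e$.
\end{lemma}

\begin{proof}
  Choose an integer function $z\equiv\varphi\pmod6$ equal to $a_e$ on the legs.
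  The sum $\sum_v\partial z(v)$ is divisible by six. We first arrange that it is
  divisible by twelve. In case~(i) this holds by~\eqref{eq:sum}.

  In case~(ii), consider the subgraph of edges whose values are nonzero modulo
  three. By~\eqref{eq:sum}, the component containing its only leg is not
  balanced, so it contains an unbalanced circuit. Adding $3$ to $z$ and to
  $\varphi$ on this circuit gives another nowhere-zero $\Z_6$-flow, and changes
  $\sum_v\partial z(v)$ by $6$ modulo $12$. We make this change if necessary.

  Now consider any $\alpha$. If $\alpha=0$, then $w(E(B))=0>6q-12$. Otherwise
  every component of $B-A$ sends at least two edges to $A$.
  By~\eqref{eq:weights}, these edges have total weight at least four, and at
  least six unless the component is a side or meets a leg. A leg $e$ with its
  end in $A$ has weight at least $-\abs{a_e}$. Therefore
  \[
    w(E(B))\ge6q-2s-\sum_{e\text{ a leg}}\max\{\abs{a_e},2\}>6q-12,
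  \]
  and Lemma~\ref{lem:barrier}(b) shows that a lift exists.
\end{proof}

The next lemma is Seymour's construction~\cite{Seymour}, with unbalanced
circuits allowed. Signed versions of this construction also
underlie~\cite{Zyka,DeVos,DLLLZZ}.

\begin{lemma}\label{lem:greedy}
  Let $X$ be a vertex set of a cubic signed graph $G$. Suppose that every
  nonempty $Y\subseteq X$ with $G[Y]$ balanced satisfies $\abs{\delta(Y)}\ge3$
  or $\abs{\delta(Y)\cap\delta(X)}\ge2$. Then the edges meeting $X$ can be given
  nonzero values in $\Z_6$ so that conservation holds on $X$ and all edges of
  $\delta(X)$ are even.
\end{lemma}

\begin{proof}
  The hypothesis passes to subsets of $X$, so we may use induction on
  $\abs X$. Let $X$ be nonempty. Choose a $2$-edge-connected component of
  $G[X]$, with vertex set $Y$, that sends at most one edge to $X\setminus Y$. If
  it is unbalanced, let $R$ be an unbalanced circuit in it. Otherwise there are
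  two edges $e,e'\in\delta(Y)\cap\delta(X)$. In that case let $R$ be the vertex
  of $Y$ if $\abs Y=1$, and a circuit of $G[Y]$ meeting both $e$ and $e'$ if
  $\abs Y>1$.

  Apply induction to $X\setminus V(R)$, and give the value $2$ to each
  unassigned edge that meets $R$ and is not on $R$. If $R$ is unbalanced,
  (R1) gives values modulo three on $R$. If $R$ is balanced, we change the
  values of $e$ and $e'$ within $\{2,4\}$ so that~(R2) applies after switching.
  This is possible because every element of $\Z_3$ is a sum of two nonzero
  elements, and it affects no vertex of $X\setminus V(R)$. Finally, make all
  edges of $R$ odd.
\end{proof}

\subsection{Minimal sides}

For the rest of Section~\ref{sec:piece}, let $B$ be as in
Theorem~\ref{thm:piece}, with vertex set $V$. Every nonempty proper subset of
$V$ sends at least two edges to its complement. The standard inequalities for
cut sizes therefore give the following for any sides $S$ and $T$.
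\begin{enumerate}[(S1)]
  \item If $S\cap T\ne\varnothing$ and $S\cup T\ne V$, then $S\cap T$ and
    $S\cup T$ are sides.
  \item If $S\setminus T$ and $T\setminus S$ are nonempty, then both are sides.
\end{enumerate}
An \emph{atom} is an inclusion-minimal side. Every side contains an atom.
By~(S2), an atom that meets a side is contained in it. In particular, distinct
atoms are disjoint.

Let $S$ be a side containing exactly one atom. Since $B$ is cubic,
$\abs S\ge2$. Moreover $B[S]$ is $2$-edge-connected: if $S$ could be split into
two nonempty parts joined by at most one edge, both parts would be sides. Hence
the two edges of $\delta(S)$ have distinct ends in $S$. We call these ends the
\emph{terminals} of $S$.

The proof of the next lemma starts with the usual argument for finding a
non-separating circuit, which goes back to Tutte~\cite{Tutte1963}.

\begin{lemma}\label{lem:chord}
  For every atom $S$, the graph $B[S]$ contains a path $P$ between the terminals
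  and an edge $g\notin E(P)$ that forms an unbalanced circuit with a subpath
  of~$P$.
\end{lemma}

\begin{proof}
  Obtain a $2$-connected graph $J$ from $B[S]$ by adding a vertex $r$ adjacent
  to both terminals. Choose an unbalanced circuit $Z$ of $B[S]$ for which the
  component $O$ of $J-V(Z)$ containing $r$ is largest. Let $N$ be the set of
  vertices of $Z$ with a neighbour in $O$. Each vertex of $Z$ meets exactly one
  edge of $J$ outside $Z$, so $\abs N\ge2$.

  We claim that $N=V(Z)$. If not, let $I$ be a maximal subpath of $Z$ avoiding
  $N$. Let $Y$ consist of the vertices of $I$ and of all components of $J-V(Z)$
  adjacent to $I$. Then $Y$ is a proper subset of $S$, so it is not a side, and
  some edge outside $Z$ leaves it. This gives a path $Q$ from a vertex
  $x\in V(I)$ to a vertex $y\in V(Z)\setminus V(I)$ that avoids $O$ and has no
  edge or internal vertex on $Z$. We have $y\notin N$, because the third edge at
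  $y$ lies on $Q$. Hence both $x$--$y$ paths in $Z$ have an internal vertex in
  $N$. One of them forms an unbalanced circuit with $Q$. That circuit avoids $O$
  and a vertex of $N$, contrary to the choice of $Z$.

  By Menger's theorem, $J$ has two paths from $r$ to $Z$ that share only $r$ and
  meet $Z$ only in their ends $u$ and $v$. Choose them so that $u$ and $v$ are
  as close as possible on $Z$. Suppose that a shortest $u$--$v$ path in $Z$ has
  an internal vertex $t$. Since $t\in N$, we can follow a path from $t$ through
  $O$ towards $r$ until it first meets one of the two paths. This happens before
  $r$ is reached, because $r$ has degree two. Rerouting that path to $t$ brings
  the two ends closer, a contradiction.

  Thus $Z$ has an edge $g$ joining $u$ and $v$. Let $P$ be the union of $Z-g$
  and the two paths, with $r$ deleted.
\end{proof}

Fix such a path $P_S$ for each atom $S$. Replacing the subpath by $g$ gives a
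second path between the terminals. The numbers of negative edges on these two
paths have different parities.

\subsection{An extremal family of circuits}

In this subsection assume that $B$ has a leg or at least three atoms. The
\emph{link} of an atom is the union of all sides that contain it and no other
atom. A union of sides containing at most two atoms in total is not $V$.
By~(S1), therefore, each link is a side containing exactly one atom, and
distinct links are disjoint.

\begin{lemma}\label{lem:circuits}
  There is a family $\cD$ of vertex-disjoint circuits of $B$, some of them
  designated \emph{long}, with the following properties.
  \begin{enumerate}[(a)]
    \item Every member that is not long is unbalanced. A long member meets at
      least two links, and contains $P_S$ for the atom $S$ of each link that it
      meets.
    \item If $B$ has an atom, then $\cD$ is nonempty. If $B$ has at least two
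      atoms, then $\cD$ has a long member.
    \item Let $T$ be a side that meets no long member, and suppose that no
      member of $\cD$ uses $\delta(T)$. Then every even subgraph of $B$
      containing $\delta(T)$ also contains $\delta(L)$ for some link $L$ met by
      a long member.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Contract every link to a vertex of degree two, called a \emph{mark}, and
  discard the legs. The resulting graph $H$ is $2$-edge-connected and has
  maximum degree at most three. Call a circuit of $H$ \emph{short} if it
  contains exactly one mark, and \emph{long} if it contains more. Choose a
  family $\cC$ of disjoint short or long circuits that covers as many marks as
  possible. Subject to this, let its long members cover as many marks as
  possible.

  Obtain $H^\circ$ from $H$ by contracting each short member of $\cC$. Call
  these contracted vertices and the uncovered marks \emph{special}. A circuit of
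  $H^\circ$ expands to a circuit of $H$ through the marks of all its special
  vertices: in each contracted circuit, use the route that contains the mark.
  This has two consequences.

  \smallskip\noindent\emph{Claim 1. An even subgraph of $H$ that contains an
  uncovered mark also contains a mark of a long member of $\cC$.}

  Otherwise $H^\circ$ has a circuit through that uncovered mark that avoids all
  marks of long members. Expand it to a circuit $Z$ of $H$ as above. Discard the
  short members of $\cC$ that meet $Z$, and take the symmetric difference of $Z$
  with the union of the remaining members. The result is a union of disjoint
  circuits. It covers every mark covered by $\cC$ and at least one more.
  Omitting its circuits without marks gives a contradiction.

  \smallskip\noindent\emph{Claim 2. Suppose that $H[U]$ is $2$-edge-connected,
  and that every member of $\cC$ meeting $U$ is short and lies in $H[U]$. Then
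  $U$ contains at most one mark.}

  Otherwise the image of $H[U]$ in $H^\circ$ has two special vertices. Take a
  shortest path between two such vertices in this image. The image is
  $2$-edge-connected, and the internal vertices of the path have degree at most
  three, so they are not cut vertices. Hence the ends of the path lie on a
  common circuit of the image. Expand this circuit, and substitute it for the
  short members that it meets. No mark becomes uncovered and more marks lie on
  long members, a contradiction.

  \smallskip
  We now define $\cD$. If $L$ is the link of an atom $S$, then some circuit of
  $B$ uses both $\delta(L)$ and $\delta(S)$. So $B[L]$ has a path between its
  terminals that passes through $S$. Its part in $S$ can be replaced by any path
  of $B[S]$ between the terminals of $S$. Use such paths to expand each member
  of $\cC$ to a circuit of $B$. For a long member use $P_S$ in every atom, and
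  call the resulting circuit long. For a short member choose the path in its
  atom so that the resulting circuit is unbalanced.

  Next, for each uncovered link $L$ different from its atom $S$, take a circuit
  of $B[L]$ through a terminal of $L$ and a vertex of $S$. No side properly
  contained in $L$ contains a terminal of $L$, because $B[L]$ is
  $2$-edge-connected. This circuit therefore uses $\delta(T)$ for every side
  $T\subsetneq L$, including $T=S$. Reroute it in $S$ to make it unbalanced, and
  add it to $\cD$.

  Property~(a) holds by construction. Every mark lies on a circuit of $H$, which
  gives the first part of~(b). Claim~2 with $U=V(H)$ gives the second.

  Let $T$ be as in~(c). We first show that every link is contained in $T$ or
  disjoint from it. If $T$ contains only one atom, then $T$ lies in the link $L$
  of that atom. Since no member of $\cD$ uses $\delta(T)$, the construction
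  forces $T=L$. Suppose instead that $T$ contains at least two atoms, and that a
  link $L$ meets $T$ without lying in $T$. By~(S2), $L\setminus T$ is a side, so
  it contains the atom of $L$. Then $L\cap T$ is not a side, and~(S1) gives
  $L\cup T=V$. Thus $T$ contains all atoms but one. By~(a) and~(b) it meets a
  long member, a contradiction.

  We may now regard $T$ as a vertex set of $H$. The graph $H[T]$ is connected
  and its $2$-edge-connected components form a chain, because $H$ is
  $2$-edge-connected and only two edges leave $T$. Let $U$ be the vertex set of
  the first component. Exactly two edges leave $U$, and at least one of them
  lies in $\delta(T)$. So $U$ corresponds to a side of $B$ and contains a mark.
  No member of $\cC$ uses $\delta(U)$, so Claim~2 shows that this mark is
  unique. By the definition of a link, $U$ consists of this mark alone. The mark
  is uncovered, and every even subgraph containing $\delta(T)$ passes through
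  it. Claim~1 now gives~(c).
\end{proof}

\subsection{Completing the proof}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{thm:piece}]
If $B$ has legs, let $e_0$ be the chosen leg and $a\in\{\pm2,\pm4\}$ its
prescribed value. We regard $e_0$ as fixed and all other legs as free.

Suppose first that $B$ has no free leg and at most two atoms. Then it has at
most two pairwise disjoint sides. If there is no leg, apply
Theorem~\ref{thm:balanced} and Lemma~\ref{lem:few}(i). If $e_0$ is the only
leg, then $B$ is unbalanced, by~\eqref{eq:sum} and flow-admissibility. Every
nonempty $Y\subsetneq V$ with $\abs{\delta(Y)}\le2$ is a side, and so is also
unbalanced. Lemma~\ref{lem:greedy} with $X=V$ gives a nowhere-zero $\Z_6$-flow
in which $e_0$ is even. Negate this flow if necessary so that its value on
$e_0$ is $a$ modulo six, and apply Lemma~\ref{lem:few}(ii).

From now on $B$ has a free leg or at least three atoms. Let $\cD$ be given by
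Lemma~\ref{lem:circuits}.

\medskip\noindent\emph{Step 1: a flow modulo six.}
Let $X$ be the set of vertices on no member of $\cD$. Every nonempty balanced
$Y\subsetneq V$ has $\abs{\delta(Y)}\ge3$. If $X=V$, then there are no atoms,
so $B$ has at least two legs. Hence Lemma~\ref{lem:greedy} applies to $X$. Use
it, and give the value $2$ to every unassigned edge not on a member of $\cD$.
All edges on members of $\cD$ will be odd. It remains to choose their values
modulo three, and~(R1) does this for the members that are not long.

Let $D$ be a long member, passing through the atoms $S_1,\dots,S_k$ in this
order, where $k\ge2$. Write $x_i,x_i'\in\Z_3$ for the values on the edges by
which $D$ enters and leaves $S_i$. We claim that there is
$\sigma_i\in\{\pm1\}$ such that, whenever
\begin{equation}\label{eq:jump}
  x_i'\ne\sigma_ix_i,
\end{equation}
the values modulo three inside $S_i$ can be chosen so that conservation holds
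on $S_i$ and the even edges remain nonzero.

To see this, switch so that $P_{S_i}$ is positive. Let $\nu$ be the total
contribution at the vertices of $P_{S_i}$ of the edges of $B[S_i]$ not on this
path. The edge $g$ of Lemma~\ref{lem:chord} is now negative and has both ends
on the path. Its two nonzero values give different values of $\nu$, so we can
make $\nu\ne0$. Negating the values on all edges of $B[S_i]$ not on $P_{S_i}$
negates $\nu$, and preserves conservation at the vertices off the path. Thus
$\nu$ can be either nonzero element of $\Z_3$. By~(R2) we need only
$\pm x_i\pm x_i'+\nu=0$, with fixed signs, and the claim follows.

Between consecutive atoms, conservation along $D$ makes $x_{i+1}$ a bijective
function of $x_i'$, with indices taken cyclically. Put $x_1'=0$. For
$i=2,\dots,k-1$ in turn, choose $x_i'$ so that exactly one of $x_i,x_i'$ is
zero. This determines $x_k$. The two choices $x_1=\pm1$ require different
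values of $x_k'$, so one of them satisfies~\eqref{eq:jump} for $i=k$.
Condition~\eqref{eq:jump} then holds for every $i$.

We have constructed a nowhere-zero $\Z_6$-flow $\varphi$ of $B$ in which all
legs are even. If $e_0$ exists, we negate $\varphi$ if necessary so that
$\varphi(e_0)\equiv a\pmod6$.

\medskip\noindent\emph{Step 2: deleting atoms.}
For each long member $D$, delete the atoms $S_1,\dots,S_{k-1}$. Every edge from
a deleted atom to a remaining vertex becomes a free leg. Let $B'$ be the
resulting signed graph. The edges of $D$ that are not inside deleted atoms form
$k-1$ paths, each running from one deleted atom to the next. We call them the
\emph{arcs} of $D$.

It suffices to lift $\varphi$ on $B'$. Indeed, given such a lift, assign to each
edge between two deleted atoms any integer of absolute value at most seven in
its residue class. Each deleted atom, with its two cut edges as legs, is a piece
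without sides. One leg has value $\pm3$. The other has absolute value at most
seven and is not divisible by three. Since $3+7<12$, Lemma~\ref{lem:few}(ii)
extends the flow into the atom. The legs of $B$ are even, so their values lie
in $\{\pm2,\pm4\}$.

Suppose then that $\varphi$ has no lift on $B'$. Take $\alpha$ as in
Lemma~\ref{lem:barrier}(a), so that $w(E(B'))\le6q-6$.

\medskip\noindent\emph{Step 3: counting weights.}
No closed component of $B'-A$ has vertex set $V$, since $B$ has a free leg or
some atom was deleted. Each closed component therefore sends at least two edges
to $A$, of total weight at least four. Let $\cT$ be the family of closed
components that are sides of $B$ and have two even cut edges. Any other closed
component that does not meet $e_0$ sends at least three edges, or two odd
edges, to $A$. By~\eqref{eq:weights}, their total weight is at least six.

No member of $\cD$ uses $\delta(T)$ for $T\in\cT$, because these edges are even.
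Every long member visits a deleted atom, so no long member meets $T$. Thus
Lemma~\ref{lem:circuits}(c) applies to every $T\in\cT$.

Consider the subgraph of $B'$ induced by $A$ and all closed components not in
$\cT$. Call its components \emph{regions}. For a region $W$, let $q(W)$ be the
number of closed components in $W$, and put
\[
  \varepsilon(W)=\sum_{e\text{ meets }A\cap W}w(e)\;-\;6q(W).
\]
An edge with both ends in $A$ lies within one region. Hence the sum in this
definition is congruent modulo six to
$\sum_{v\in A\cap W}\alpha(v)\partial\varphi(v)=0$, and
\begin{equation}\label{eq:upper}
  \varepsilon(W)\equiv0\pmod6,
  \qquad
  \sum_W\varepsilon(W)=w(E(B'))-6(q-\abs\cT)\le6\abs\cT-6.
\end{equation}

Let $d(W)$ be the number of edges from $W$ to members of $\cT$, and let $p(W)$
be the number of arcs that meet $W$. Starting from a vertex of such an arc in
$W$, follow the arc in both directions until it leaves $W$. This gives two odd
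edges. Each is a free leg at $A\cap W$ or an edge from $A\cap W$ to an open
component, and so has weight at least three. Distinct arcs are edge-disjoint.
Consequently, if $W$ does not meet $e_0$, then
\begin{equation}\label{eq:region}
  \varepsilon(W)\ge2d(W)+6p(W).
\end{equation}
If $W$ meets $e_0$, this bound decreases by at most four. Indeed, either $e_0$
meets $A$ and $w(e_0)\ge-4$, or $e_0$ meets a closed component whose edges to
$A$ have total weight at least four.

Since $\varepsilon(W)$ is divisible by six, it is nonnegative for every region.
By~\eqref{eq:upper}, $\cT$ is nonempty. Let $W_1,\dots,W_m$ be the regions with
$d(W)>0$. Divisibility by six improves~\eqref{eq:region} to
$\varepsilon(W_j)\ge6p(W_j)+6$, except that a region meeting $e_0$ may only
satisfy $\varepsilon(W_j)\ge6p(W_j)$. Substituting in~\eqref{eq:upper} gives
\begin{equation}\label{eq:many}
  \abs\cT\ge m+\sum_{j=1}^mp(W_j).
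\end{equation}

\medskip\noindent\emph{Step 4: using extremality.}
Let $\Omega$ be the union of the vertex sets of $W_1,\dots,W_m$ and of the
members of $\cT$. Let $\mathcal Z$ be the binary vector space of even subgraphs
of $B[\Omega]$. For $Z\in\mathcal Z$, let $\pi(Z)\in\Z_2^{\cT}$ indicate the
sides $T\in\cT$ with $\delta(T)\subseteq Z$. Regard each $T\in\cT$ as an edge
joining the regions at the outer ends of $\delta(T)$. This defines a multigraph
with $m$ vertices. The regions and the members of $\cT$ are connected, so the
image of the linear map $\pi$ is the cycle space of this multigraph. Hence
\begin{equation}\label{eq:rank}
  \operatorname{rank}\pi\ge\abs\cT-m+1.
\end{equation}

For a long member $D$ meeting $k$ links, let
$\lambda_D(Z)\in\Z_2^k/\langle(1,\dots,1)\rangle$ indicate those of its links
$L$ with $\delta(L)\subseteq Z$. Suppose that $\lambda_D(Z)=0$ for every long
$D$. Adding suitable long members to $Z$ gives an even subgraph of $B$ that
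contains $\delta(L)$ for no link $L$ met by a long member. This does not change
its intersection with $\delta(T)$ for any $T\in\cT$. By
Lemma~\ref{lem:circuits}(c), $\pi(Z)=0$. It follows that
$\operatorname{rank}\pi\le\sum_D\operatorname{rank}\lambda_D$.

Let $p_D$ be the number of arcs of $D$ that meet $\Omega$. We claim that
$\operatorname{rank}\lambda_D\le p_D$. If $p_D=0$, then $\lambda_D=0$. If
$p_D=k-1$, the target space has dimension $p_D$. In the remaining case, at most
$p_D-1$ deleted atoms of $D$ have both adjacent arcs meeting $\Omega$. The cut
edges of the link of a deleted atom lie on the two arcs adjacent to that atom.
So only the links of these atoms, and the link of $S_k$, can have their cut
edges in a member of $\mathcal Z$. These are at most $p_D$ links, which proves
the claim.

An arc that meets $\Omega$ meets some $W_j$, because it avoids the members of
$\cT$. Together with~\eqref{eq:rank}, this gives
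\[
  \abs\cT-m+1\le\sum_Dp_D\le\sum_{j=1}^mp(W_j),
\]
contrary to~\eqref{eq:many}. Thus $\varphi$ has a lift on $B'$, and the theorem
follows from Step~2.
\end{proof}

\section{Proof of the 8-flow theorem}\label{sec:main}

To remove balanced sides we use a well-known consequence of
Theorem~\ref{thm:seymour}, whose short proof we recall.

\begin{lemma}\label{lem:prescribe}
  Let $G$ be a bridgeless graph without legs or negative edges, let
  $e\in E(G)$, and let $a$ be an integer with $1\le\abs a\le7$. Then $G$ has a
  nowhere-zero $8$-flow with value $a$ on $e$.
\end{lemma}

\begin{proof}
  We may assume that $a>0$. For $F\subseteq E(G)\setminus\{e\}$, count the
  $\Z_8$-flows of $G-F$ with a given nonzero value on $e$. There are none if $e$
  is a bridge of $G-F$. Otherwise they form one eighth of all $\Z_8$-flows of
  $G-F$. By inclusion--exclusion, each nonzero value on $e$ occurs in equally
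  many nowhere-zero $\Z_8$-flows of $G$. This number is positive by
  Theorem~\ref{thm:seymour}.

  Represent one such flow by $r\colon E(G)\to\{1,\dots,7\}$ with $r(e)=a$. The
  polytope $\{x\in[0,1]^{E(G)}:\partial x=\partial r/8\}$ is integral by total
  unimodularity. It contains $r/8$, so it has an integral point $x$ with
  $x(e)=0$. The flow $r-8x$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We first reduce to cubic graphs. Let $f$ be a nowhere-zero integer flow of a
  signed graph, and let $v$ have degree at least four. Among any three nonzero
  integers, some two have nonzero sum. So two half-edges at $v$ make a nonzero
  total contribution to $\partial f(v)$. Move them to a new vertex, and join it
  to $v$ by a positive edge. The new graph is flow-admissible, and contracting
  the new edge turns its nowhere-zero $8$-flows into such flows of the old
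  graph. Repeat this until all degrees are at most three.

  There are no vertices of degree one. Discard isolated vertices and components
  that are circuits; the latter have nowhere-zero $2$-flows. Suppress each
  remaining vertex of degree two, giving the new edge the product of the two old
  signs. This does not affect the existence of a nowhere-zero $k$-flow for
  any~$k$.

  If the theorem fails, there is therefore a cubic counterexample $G$. Choose it
  with the fewest vertices, so that it is connected. Suppose that $G[S]$ is
  connected and balanced for some $S$ with $\abs{\delta(S)}=2$. Switch so that
  $G[S]$ is positive. Contract it and suppress the resulting vertex. This gives
  a smaller flow-admissible cubic signed graph, which has a nowhere-zero
  $8$-flow. In $G$, that flow sends some value into $S$ along one cut edge and
  the same value out along the other. Add to $G[S]$ a positive edge between the
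  ends of these cut edges. The resulting graph inherits a nowhere-zero flow from
  $G$, so it is bridgeless. Lemma~\ref{lem:prescribe} now extends the $8$-flow
  over $S$, a contradiction.

  Regard each $2$-edge-connected component of $G$ as a piece whose legs are the
  incident bridges. It is flow-admissible. Its sides are connected, so they are
  unbalanced by the preceding paragraph. The pieces and bridges form a tree.
  Apply Theorem~\ref{thm:piece} to one piece, and then to the others in order of
  distance from it. At each step prescribe the value already chosen on the
  bridge to the preceding piece; this value lies in $\{\pm2,\pm4\}$. The flows
  combine to a nowhere-zero $8$-flow of $G$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

By Theorem~\ref{thm:main}, the least $k$ for which every flow-admissible signed
graph has a nowhere-zero $k$-flow is $6$, $7$, or $8$. Our proof needs the
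values $\pm7$ for~\eqref{eq:weights}. Without them, an edge of residue $\pm1$
can have weight one, and cuts with weights $(1,1,2)$ or $(1,1,1,1)$ can also
obstruct a lift. Our argument does not handle these cuts. This suggests two
steps towards Conjecture~\ref{conj:bouchet}.

\begin{question}
  Does every flow-admissible cyclically $4$-edge-connected cubic signed graph
  have a nowhere-zero $6$-flow?
\end{question}

\begin{question}
  Does every flow-admissible signed graph have a nowhere-zero $7$-flow?
\end{question}

\begin{thebibliography}{99}

\bibitem{AGKM}
S.~Akbari, N.~Ghareghani, G.~B. Khosrovshahi, and A.~Mahmoody,
\emph{On zero-sum 6-flows of graphs},
Linear Algebra Appl. \textbf{430} (2009), 3047--3052.

\bibitem{Bouchet}
A.~Bouchet,
\emph{Nowhere-zero integral flows on a bidirected graph},
J. Combin. Theory Ser. B \textbf{34} (1983), 279--292.

\bibitem{DeVos}
M.~DeVos,
\emph{Flows on bidirected graphs},
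preprint (2013), \texttt{arXiv:1310.8406}.

\bibitem{DLLLZZ}
M.~DeVos, J.~Li, Y.~Lu, R.~Luo, C.-Q. Zhang, and Z.~Zhang,
\emph{Flows on flow-admissible signed graphs},
J. Combin. Theory Ser. B \textbf{149} (2021), 198--221.

\bibitem{DNS}
M.~DeVos, K.~Nurse, and R.~\v{S}\'amal,
\emph{Nowhere-zero 8-flows in 3-edge-connected signed graphs},
preprint (2025), \texttt{arXiv:2512.18923}.

\bibitem{EJ}
J.~Edmonds and E.~L. Johnson,
\emph{Matching: a well-solved class of integer linear programs},
in \emph{Combinatorial Structures and Their Applications}, Gordon and Breach,
1970, pp.~89--92.

\bibitem{HO}
A.~Hoffmann-Ostenhof,
\emph{Nowhere-zero flows and structures in cubic graphs},
Ph.D. thesis, University of Vienna, 2011.

\bibitem{Jaeger}
F.~Jaeger,
\emph{Flows and generalized coloring theorems in graphs},
J. Combin. Theory Ser. B \textbf{26} (1979), 205--216.

\bibitem{LMSZ}
R.~Luo, E.~M\'a\v{c}ajov\'a, M.~\v{S}koviera, and C.-Q. Zhang,
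\emph{An 8-flow theorem for signed graphs},
preprint (2024).

\bibitem{Ma}
J.~Ma,
\emph{A proof of the 3-Decomposition Conjecture},
preprint (2026), \texttt{arXiv:2608.25385}.

\bibitem{Nurse}
K.~Nurse,
\emph{Bouchet's conjecture for cyclically 5-edge-connected, cubic signed graphs},
preprint (2026), \texttt{arXiv:2601.05692}.

\bibitem{RZ}
A.~Raspaud and X.~Zhu,
\emph{Circular flow on signed graphs},
J. Combin. Theory Ser. B \textbf{101} (2011), 464--479.

\bibitem{Schrijver}
A.~Schrijver,
\emph{Combinatorial Optimization: Polyhedra and Efficiency},
Springer, 2003.

\bibitem{Seymour}
P.~D. Seymour,
\emph{Nowhere-zero 6-flows},
J. Combin. Theory Ser. B \textbf{30} (1981), 130--135.

\bibitem{Tutte1952}
W.~T. Tutte,
\emph{The factors of graphs},
Canad. J. Math. \textbf{4} (1952), 314--328.

\bibitem{Tutte1963}
W.~T. Tutte,
\emph{How to draw a graph},
Proc. London Math. Soc. (3) \textbf{13} (1963), 743--767.

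\bibitem{Zyka}
O.~Z\'yka,
\emph{Nowhere-zero 30-flow on bidirected graphs},
thesis, Charles University, Prague, 1987.

\end{thebibliography}
\end{document}
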